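\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\NSW}{NSW}
\DeclareMathOperator{\OPT}{OPT}

\title{A 1.8-Approximation for Nash Social Welfare\\ by Auction and Cycle Cancellation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time $1.8$-approximation algorithm for the symmetric Nash social welfare (NSW) problem with submodular valuations. The best previous factor was $3.56+\eps$, and no factor below $\ee/(\ee-1)\simeq1.582$ is possible. For the asymmetric problem, the algorithm attains the factor $1.8\,\omega$ when no weight exceeds $\omega$ times the average.

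We also prove that the factor $\ee/(\ee-1)$ cannot be attained for the asymmetric problem: for some constant $\eps_0>0$, an $(\ee/(\ee-1)+\eps_0)$-approximation requires exponentially many value queries. Hence asymmetric NSW is strictly harder than utilitarian welfare in the value oracle model.
\end{abstract}

\section{Introduction}
An instance of the Nash social welfare (NSW) problem consists of a set $A$ of $n$ agents and a set $M$ of $m$ indivisible items. Agent $i$ has a valuation $v_i:2^M\to\mathbb{R}_{\ge0}$ and a weight $w_i>0$, and the weights sum to one. The goal is to find a partition $\mathcal S=(S_i)_{i\in A}$ of $M$ maximizing
\[
\NSW(\mathcal S)=\prod_{i\in A}v_i(S_i)^{w_i}.
\]
The problem is \emph{symmetric} if all weights are $1/n$, and \emph{asymmetric} in general. We write $\OPT$ for the optimum value, and call $\mathcal S$ an \emph{$\alpha$-approximation} if $\NSW(\mathcal S)\ge\OPT/\alpha$. We measure the imbalance of the weights by
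\[
D(w)=\sum_{i\in A}w_i\log(nw_i).
\]
This is zero for symmetric instances, and $\ee^{D(w)}\le nw_{\max}$, where $w_{\max}$ is the largest weight.

\paragraph{Submodular valuation functions}
All valuations in this paper are monotone, vanish on the empty set, and are \emph{submodular}: $v(S\cup\{j\})-v(S)\ge v(T\cup\{j\})-v(T)$ for $S\subseteq T$ and $j\notin T$. They are accessed through value queries. We let $V$ denote the largest ratio between two positive singleton values of the same agent.

\paragraph{Our contributions}
Garg, Husi\'c, Li, V\'egh, and Vondr\'ak \cite{GHLVV} obtained the factor $4+\eps$ for symmetric instances and $(nw_{\max}+2+\eps)\ee$ for asymmetric ones. Bei, Feng, Hu, Li, and Zhang \cite{BFHLZ} improved both to $3.56+\eps$, which is the best factor known to us. Our main result nearly halves it in the symmetric case.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, with probability at least $0.99$, returns a $1.8\,\ee^{D(w)}$-approximation to the NSW problem with submodular valuations. In particular, it gives a $1.8$-approximation for symmetric instances. It uses a number of arithmetic operations and value queries polynomial in $n$, $m$, and $\log V$.
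\end{theorem}

For asymmetric instances, this improves on \cite{BFHLZ} whenever $\ee^{D(w)}\le1.97$. For more uneven weights, their factor remains the better one.

An allocation is \emph{$\frac12$-EFX} if $v_i(S_i)\ge\frac12v_i(S_k\setminus\{j\})$ for all agents $i,k$ and all $j\in S_k$. By \cite[Theorem 1.2]{GHLVV}, any allocation in a symmetric instance can be turned in polynomial time into a complete $\frac12$-EFX allocation with at least half its NSW value. This gives the following improvement of the factor $8+\eps$ in that paper.

\begin{corollary}
For symmetric instances with submodular valuations, a complete $\frac12$-EFX allocation that is a $3.6$-approximation can be found in randomized polynomial time.
\end{corollary}

The natural target for NSW is $\ee/(\ee-1)$, the optimal factor for utilitarian welfare with submodular valuations \cite{CCPV,MSV}. It is asked in \cite{GHLVV} whether the two objectives can be separated. Our second result does so for the asymmetric problem.

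\begin{theorem}\label{thm:hard}
There is a constant $\eps_0>0$ with the following property. Any randomized algorithm that returns an $\big(\frac{\ee}{\ee-1}+\eps_0\big)$-approximation to the asymmetric NSW problem with submodular valuations, with probability at least $1/2$, makes $2^{\Omega(\sqrt m)}$ value queries in the worst case.
\end{theorem}

We do not settle the symmetric case. Its optimal factor now lies between $\ee/(\ee-1)$ and $1.8$.

\subsection{Related work}
\paragraph{Prior work on approximating NSW}
For additive valuations, Cole and Gkatzelis \cite{CG} found the first constant-factor approximation. The factor $\ee^{1/\ee}+\eps$ was reached by Barman, Krishnamurthy, and Vaish \cite{BKV} for symmetric instances and by Feng and Li \cite{FL} for arbitrary weights. Viswanathan \cite{Vis} recently gave a better-than-$\ee^{1/\ee}$ approximation for additive valuations.

For submodular valuations, Li and Vondr\'ak \cite{LV} gave the first constant factor in the symmetric case, and Feng, Hu, Li, and Zhang \cite{FHLZ} gave the first one for arbitrary weights. These were followed by \cite{GHLVV} and \cite{BFHLZ}, respectively. Chekuri, Kulkarni, Mehta, and Vondr\'ak \cite{CKMV} obtained a $5$-approximation for symmetric instances from a cycle cancellation technique, which we build on. Guarantees that depend on $D(w)$ appear in \cite{BLPS} for additive valuations, in \cite{GHLVV} for submodular ones (the factor $3(\ee+\eps)\ee^{D(w)}$, credited there to Natura), and in \cite{CFHLZ} for subadditive ones.

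\paragraph{Prior work on lower bounds}
Garg, Kulkarni, and Kulkarni \cite{GKK} showed that approximating symmetric submodular NSW within a factor below $\ee/(\ee-1)$ is NP-hard. Bei et al.\ \cite{BFHLZ} showed that the configuration LP for the asymmetric problem has integrality gap at least $2^{\log2}\simeq1.617$. That bound concerns one relaxation, whereas Theorem~\ref{thm:hard} applies to all algorithms.

\paragraph{Notation}
Logarithms are natural, and $x^+=\max\{x,0\}$. We abbreviate $f(\{j\})$ as $f(j)$ and $S\cup\{j\}$ as $S+j$. We write $z(S)=\sum_{j\in S}z_j$, and $\one_S$ for the indicator vector of $S$. For $z\in[0,1]^M$, let $R(z)$ contain each item $j$ independently with probability $z_j$. The \emph{multilinear extension} of a valuation $f$ is $F(z)=\E f(R(z))$. It is affine in each coordinate, and monotonicity and submodularity give (see \cite{CCPV})
\begin{equation}\label{eq:multi}
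0\le\partial_jF\le f(j),\qquad \partial_j\partial_kF\le0,\qquad f(T)\le F(z)+\nabla F(z)\cdot\one_T\quad\forall T\subseteq M.
\end{equation}

\paragraph{Overview of the paper}
Theorem~\ref{thm:main} is proved in Section~\ref{sec:alg}, and Section~\ref{sec:tech} relates the method to earlier ones. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}, and Section~\ref{sec:conc} lists open problems. Two numerical inequalities are verified in Appendix~\ref{sec:app}.

\section{Approximation algorithm for Nash social welfare}\label{sec:alg}
Algorithm~\ref{alg:main} repeatedly runs an auction on a fractional allocation $\xi$ and updates $\xi$. It then rounds the best auction outcome. We use the parameters
\[
c=\frac{\ee}{\ee-1},\qquad\theta=0.89,\qquad\kappa=c\,\theta\simeq1.408,\qquad\delta=\frac1{10^6nm}.
\]

\begin{algorithm}[htb]
\DontPrintSemicolon
$\xi_{ij}\gets1/n$ for all $i\in A$, $j\in M$\;
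\For{$K=\lceil2\log(2n)/\delta^2\rceil$ rounds}{
run \texttt{Auction}$(\xi)$ and record its outcome\tcp*{Phase 1}
$\xi_{ij}\gets\xi_{ij}\,\ee^{\delta\tilde r_{ij}}\big/\sum_{k\in A}\xi_{kj}\,\ee^{\delta\tilde r_{kj}}$ for all $i,j$\tcp*{Phase 2}}
\Return{the rounding of an outcome with the largest value $\Phi$}\tcp*{Phase 3}
\caption{Approximating NSW with submodular valuations}\label{alg:main}
\end{algorithm}

\paragraph{Preprocessing}
We may assume that the agents can be matched to distinct items of positive value, since otherwise $\OPT=0$. We scale the valuations so that all positive singleton values lie in $[1,V]$. We then replace each weight $w_i$ by $(1-\gamma)w_i+\gamma/n$, where $\gamma=\delta/\log(3mV)$. Every positive bundle value lies in $[1,mV]$, so this changes $\log\NSW$ by at most $\delta$ on every allocation of positive value. By convexity it does not increase $D(w)$. From now on, $w$ denotes the new weights, for which $1/w_i$ is polynomially bounded.

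\paragraph{Proxy valuations}
Let $f$ be a valuation. Call an item $j$ \emph{large} if $f(j)\ge\kappa$, and put $\hat f(j)=\min\{f(j),\kappa\}$. Define the continuous function
\[
\alpha(a)=\begin{cases}0&\text{if }a\le\theta,\\ \ee\,(1-\theta/a)&\text{if }\theta\le a\le\kappa,\\ 1&\text{if }a\ge\kappa,\end{cases}
\]
and for $u\in[0,1)$ let $L_u=\{j\in M:\alpha(f(j))>u\}$. The \emph{proxy} of $f$ is
\begin{equation}\label{eq:proxy}
g(S)=\int_0^1\Big(f(S\setminus L_u)+\frac1c\sum_{j\in S\cap L_u}\hat f(j)\Big)\,du .
\end{equation}
Thus $g$ counts item $j$ additively, at a discount, with probability $\alpha(f(j))$. It is a monotone submodular valuation with $g(j)\le\hat f(j)$, and the marginal value of a large item is always exactly $\theta$.

Each agent $i$ will have a \emph{level} $\rho_i>0$. We write $f_i=v_i/\rho_i$, we let $B_i$ be the set of large items for $f_i$, and we let $G_i$ be the multilinear extension of the proxy of $f_i$. All three change with $\rho_i$.

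\paragraph{Phase 1: Auction}
Each item is cut into $1/\delta$ equal \emph{pieces}, each of which is free or owned by an agent. Let $y_{ij}$ be the fraction of item $j$ owned by $i$, and let $\eta_j=\sum_iy_{ij}$. The free part of each item is shared according to $\xi$, which gives the fractional allocation
\[
z_{ij}=y_{ij}+(1-\eta_j)\,\xi_{ij}.
\]
The \emph{bid} of $i$ on $j$ is $b_{ij}=w_i\log(f_i(j)/\kappa)$, which is $-\infty$ if $v_i(j)=0$. Agent $i$ is \emph{unsatisfied} if $y_i(M)<1$ and our current estimate of $G_i(z_i)$ is below $1+3nm\delta$. The auction is shown in Algorithm~\ref{alg:auction}. The \emph{value} of its outcome is
\[
\Phi=\sum_{i\in A}w_i\log\rho_i+\sum_{j\in M}\beta_j,\qquad\text{where }\beta_j=\max_{i\in A}b_{ij}^+ .
\]

\begin{algorithm}[htb]
\DontPrintSemicolon
$\rho_i\gets mV$ for all $i\in A$; all pieces are free\;
\While{some agent $i$ is unsatisfied}{
\eIf{a piece of some item $j$ is free and $b_{ij}\ge0$, or is owned by $k$ and $b_{ij}>b_{kj}$}{$i$ takes one such piece\;}{$\rho_i\gets\ee^{-\delta}\rho_i$\;}}
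\Return{$(\rho,y,z)$}\;
\caption{\texttt{Auction}$(\xi)$}\label{alg:auction}
\end{algorithm}

\paragraph{Phase 2: Update}
Let $d_i\in[0,\kappa]^M$ be the vector that Lemma~\ref{lem:upper} below associates with $f_i$ and $z_i$. The update uses estimates $\tilde r_{ij}\in[0,2]$ of the \emph{rewards} $r_{ij}=(1-\eta_j)d_{ij}$.

\paragraph{Phase 3: Rounding}
We shift shares along cycles and paths until $z$ is integral, as described in Section~\ref{sec:round}. Items left over are assigned arbitrarily.

\medskip
The algorithm estimates the quantities $G_i(z_i)$, $\partial_jG_i(z_i)$, and $d_{ij}$. Each is the mean of a random variable in $[0,\kappa m]$ that can be sampled in polynomial time, and only polynomially many estimates are made. By Hoeffding's inequality, polynomially many fresh samples per estimate ensure that, with probability $0.99$, \emph{all estimates have additive error at most $\delta$}. We assume this event throughout.

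\subsection{Two properties of the proxy}
In this subsection, $f$ is a valuation, $g$ is its proxy, and $G$ is the multilinear extension of $g$. The first lemma bounds the value of every bundle in terms of $G$ at a given point.

\begin{lemma}\label{lem:upper}
For each $z\in[0,1]^M$ there is a vector $d\in[0,\kappa]^M$, with $d_j=\kappa$ for all large items $j$, such that
\[
f(T)\le\big(c\,G(z)+d\cdot(\one_T-z)\big)\prod_{j\in T}\max\{1,f(j)/\kappa\}\qquad\forall T\subseteq M.
\]
\end{lemma}
\begin{proof}
Let $F_u$ be the multilinear extension of $S\mapsto f(S\setminus L_u)$. Define $d=\int_0^1d^u\,du$, where
\[
d^u_j=\hat f(j)\ \text{ for }j\in L_u,\qquad d^u_j=\int_0^1\frac{\ee^s}{\ee-1}\,\partial_jF_u(sz)\,ds\ \text{ for }j\notin L_u.
\]
Large items belong to every $L_u$, so $d$ has the stated form by \eqref{eq:multi}. Also by \eqref{eq:multi}, for $s\in[0,1]$,
\[
\ee^sf(T\setminus L_u)\le\frac{d}{ds}\big(\ee^sF_u(sz)\big)+\ee^s\,\nabla F_u(sz)\cdot(\one_T-z).
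\]
Integrate over $s$, divide by $\ee-1$, and add $\sum_{j\in T\cap L_u}\hat f(j)$ to both sides. This gives
\[
f(T\setminus L_u)+\sum_{j\in T\cap L_u}\hat f(j)\le c\,F_u(z)+\sum_{j\in L_u}\hat f(j)z_j+d^u\cdot(\one_T-z).
\]
Since $f(j)=\hat f(j)\max\{1,f(j)/\kappa\}$, subadditivity shows that the left side is at least $f(T)$ divided by the product in the statement. The right side integrates over $u$ to $c\,G(z)+d\cdot(\one_T-z)$.
\end{proof}

The second lemma shows that little is lost in rounding a last fractional item. Let $h(S)=\kappa$ if $S$ contains a large item, and $h(S)=f(S)$ otherwise. Note that $h\le f$.

\begin{lemma}[Last Item Lemma]\label{lem:last}
If $z\in[0,1]^M$ has at most one fractional coordinate and $G(z)\ge1$, then $\E\log h(R(z))\ge-0.129$.
\end{lemma}
\begin{proof}
Let $I=\{j:z_j=1\}$ and $r=f(I)$. If $r\ge\theta$, then always $h(R(z))\ge\theta$, and $\log\theta>-0.117$. So assume $r<\theta$. Then $I$ is disjoint from every $L_u$, and $g(I)=h(I)=r<1$. Hence there is a fractional coordinate $z_j=p$. Put $a=\hat f(j)$, $x=1-\alpha(a)$, and $s=h(I+j)$. We have $\max\{r,a\}\le s\le r+a$ and
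\[
g(I+j)=xs+(1-x)(r+a/c).
\]
We show that $(1-p)\log r+p\log s$ is at least one of
\begin{align}
\phi(p)&=(1-p)\log(1-p\theta)+p\log(1+(1-p)\theta),\label{eq:phi}\\
\psi(p)&=(1-p)\log\frac{1-p\theta}{1-p}+p\log(\ee\theta)-\log(1+(\ee-1)p).\label{eq:psi}
\end{align}
Both are at least $-0.129$ by Lemma~\ref{lem:num}.

\emph{Case 1: $a\le\theta$.} Here $x=1$. With $\sigma=s-r\in[0,\theta]$, the condition $G(z)\ge1$ gives $r\ge1-p\sigma$ and $s\ge1+(1-p)\sigma$. The function $(1-p)\log(1-p\sigma)+p\log(1+(1-p)\sigma)$ is nonincreasing in $\sigma\in[0,\theta]$, so it is at least $\phi(p)$.

\emph{Case 2: $a>\theta$.} Here $a=\ee\theta/(\ee-1+x)$, and so $xa+(1-x)a/c=\theta$. Write $s=a+t$, where $0\le t\le r$. The condition $G(z)\ge1$ becomes
\[
(1-px)\,r+px\,t\ge1-p\theta .
\]
Scaling $(r,t)$ down until equality holds, we reach a convex combination of the points
\[
(1-p\theta,\ 1-p\theta)\qquad\text{and}\qquad\Big(\frac{1-p\theta}{1-px},\ 0\Big).
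\]
The function $(1-p)\log r+p\log(a+t)$ is increasing and concave in $(r,t)$, so it suffices to bound it at these two points. At the first, it is at least $\phi(p)$ because $a\ge\theta$. At the second, it equals
\[
(1-p)\log\frac{1-p\theta}{1-p}+p\log(\ee\theta)-\Big[(1-p)\log\frac{1-px}{1-p}+p\log(\ee-1+x)\Big].
\]
By concavity of the logarithm, the bracket is at most $\log(1+(\ee-1)p)$. This gives the bound $\psi(p)$.
\end{proof}

\subsection{Analysis of the auction}
\begin{lemma}\label{lem:auction}
The auction ends after a number of steps polynomial in $n$, $m$, and $\log V$. Its outcome satisfies the following for all $i\in A$ and $j\in M$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $y_i(M)\le1$. If $y_{ij}>0$, then $j\in B_i$ and $b_{ij}\ge\beta_j-\delta$.
\item If $\eta_j<1$, then $\beta_j\le\delta$.
\item $G_i(z_i)\le1+9nm\delta$.
\item If $y_i(M)<1$, then $G_i(z_i)\ge1+2nm\delta$.
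\end{enumerate}
\end{lemma}
\begin{proof}
Define the \emph{price} of a piece as its owner's current bid on the item, or $0$ if the piece is free. Prices are nonnegative and never decrease. We claim that at all times,
\begin{equation}\label{eq:price}
\text{every piece of item $j$ has price at least $b_{ij}-\delta$, for every agent $i$.}
\end{equation}
Initially all bids are negative. The bids of $i$ rise only when none of them exceeds the price of a corresponding piece, and then they rise by $w_i\delta\le\delta$. This proves \eqref{eq:price}. Parts (i) and (ii) follow, since an agent with $y_i(M)=1$ takes no further piece. Part (iv) follows from the stopping rule.

For (iii), note that initially $G_i(z_i)\le\sum_jf_i(j)\le1$, and that steps of other agents never increase $z_i$. Before a step of $i$ we have $G_i(z_i)\le1+4nm\delta$. Taking a piece adds at most $\theta\delta$. Lowering $\rho_i$ multiplies $f_i$ by $\ee^\delta$. With the sets $L_u$ held fixed, this multiplies the integrand in \eqref{eq:proxy} by at most $\ee^\delta$. In addition, each item joins $L_u$ for a set of values $u$ of measure at most $\ee\delta$, because $a\alpha'(a)\le\ee$. Each item that joins raises the integrand by at most $\theta$. The new value is therefore at most $\ee^\delta(1+4nm\delta)+3m\delta\le1+9nm\delta$.

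It remains to bound the number of steps. Let $\ell_i=-w_i\log\rho_i$ and $C=3+\log V$. If $v_i(j)>0$, then $\ell_i-1\le b_{ij}\le\ell_i+\log V$. Suppose that an unsatisfied agent $i$ has $\ell_i>nC$. Then for some $t\in\{1,\dots,n\}$, no $\ell_k$ lies in $((t-1)C,tC]$. Let $A'=\{k:\ell_k>tC\}$, which contains $i$. All bids of agents outside $A'$ are at most $tC-3$. By \eqref{eq:price}, if an agent of $A'$ values an item positively, then all its pieces have price above $tC-2>0$, and so they are owned within $A'$. By the matching assumption there are at least $|A'|$ such items. Hence $y_k(M)=1$ for all $k\in A'$, which is impossible as $i$ is unsatisfied.

Each $\ell_i$ starts at $-\log(mV)$ or above and rises in steps of $w_i\delta$, so each agent passes through polynomially many levels. Thus each piece has polynomially many possible prices. Its price strictly increases whenever it passes from one agent to another, and the bound follows.
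\end{proof}

\subsection{Bounding the optimum}
The auction's guarantees hold for every $\xi$. The role of the updates is to make $\Phi$ large in at least one round.

\begin{lemma}\label{lem:good}
In some round, $\Phi\ge\log\OPT-\log c-D(w)-12nm\delta$.
\end{lemma}
\begin{proof}
Let $(T_i)_{i\in A}$ be an optimal allocation, and let $o(j)$ be the agent who receives $j$ in it. Fix a round, and put $X_i=c\,G_i(z_i)+d_i\cdot(\one_{T_i}-z_i)$. Lemma~\ref{lem:upper} shows that $X_i>0$ and
\[
w_i\log v_i(T_i)\le w_i\log\rho_i+\sum_{j\in T_i}\beta_j+w_i\log X_i .
\]
Summing over the agents and using concavity of the logarithm,
\begin{equation}\label{eq:opt}
\log\OPT\le\Phi+D(w)+\sum_iw_i\log\frac{X_i}{nw_i}\le\Phi+D(w)+\log\Big(\frac1n\sum_iX_i\Big).
\end{equation}
An item is large for each of its owners, so $\sum_id_{ij}z_{ij}=\kappa\eta_j+\sum_i\xi_{ij}r_{ij}$. Moreover, $d_{o(j)j}\le\kappa$ implies $d_{o(j)j}\le\kappa\eta_j+r_{o(j)j}$. Together with Lemma~\ref{lem:auction}(iii), this gives
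\begin{equation}\label{eq:regret}
\sum_iX_i\le cn(1+9nm\delta)+\sum_{j\in M}\Big(r_{o(j)j}-\sum_i\xi_{ij}r_{ij}\Big).
\end{equation}

We now apply the standard analysis of multiplicative weights \cite{FS} to each item $j$. Let $U_i$ be the sum of $\tilde r_{ij}$ over the rounds so far, so that $\xi_{ij}$ is proportional to $\ee^{\delta U_i}$. The quantity $\log\sum_i\ee^{\delta U_i}$ starts at $\log n$ and is always at least $\delta U_{o(j)}$. By Hoeffding's lemma, it grows in each round by at most $\delta\sum_i\xi_{ij}\tilde r_{ij}+\delta^2/2$. Hence the average of $\tilde r_{o(j)j}-\sum_i\xi_{ij}\tilde r_{ij}$ over the $K$ rounds is at most $\log n/(\delta K)+\delta/2\le\delta$. For the true rewards, the average is at most $3\delta$.

Consequently, in some round the last sum in \eqref{eq:regret} is at most $3m\delta$. In that round $\frac1n\sum_iX_i\le c(1+12nm\delta)$, and \eqref{eq:opt} yields the claim.
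\end{proof}

\subsection{Rounding the outcome}\label{sec:round}
\begin{lemma}\label{lem:round}
Given any outcome of the auction, we can find in polynomial time an allocation $\mathcal S$ with $\log\NSW(\mathcal S)\ge\Phi-0.129-m\delta$.
\end{lemma}
\begin{proof}
The levels stay fixed from now on. Let $h_i$ be the function $h$ for $f_i$, and let $H=\{j:\eta_j=1\}$. We modify $z$ so that its support only shrinks and $\sum_iz_{ij}\le1$ for all $j$, with equality for $j\in H$. In particular, an agent $i$ with a positive share of $j\in H$ owned a piece of $j$ in the auction, and so $j\in B_i$.

\emph{Types of agents.} Call $i$ \emph{covered} if $z_i$ is supported on $B_i$ and $z_i(B_i)=1$. Initially, we \emph{trim} every agent with $z_i(B_i)\ge1$: we decrease her shares outside $H$ until she is covered. This is possible since $z_i(H)\le y_i(M)\le1$. Every other agent has $y_i(M)\le z_i(B_i)<1$, so Lemma~\ref{lem:auction}(iv) applies to her.

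Call an agent \emph{active} if she has at least two fractional shares, and \emph{passive} otherwise. We will perform at most $nm$ steps. After step $t$, each agent $i$ who was active during that step will satisfy
\begin{equation}\label{eq:inv}
i\text{ is covered,}\qquad\text{or}\qquad z_i(B_i)<1\ \text{ and }\ G_i(z_i)\ge1+2(nm-t)\delta.
\end{equation}
For $t=0$, this holds for all agents. Define the potential $\sum_iw_i\chi_i$, where $\chi_i=-0.129$ for active agents and $\chi_i=\E\log h_i(R(z_i))$ for passive agents. At the moment an agent becomes passive, she is either covered, and so holds exactly one large item, or she satisfies the hypothesis of Lemma~\ref{lem:last}. In both cases $\chi_i\ge-0.129$. Thus the potential starts at $-0.129$ or above, and it does not drop when an agent becomes passive.

\emph{Choosing a direction.} Consider the bipartite graph of pairs $(i,j)$ with $0<z_{ij}<1$. If it has an edge, it contains a cycle or a path between two vertices of degree one. Let $P$ be such a cycle or path. Every agent with two edges on $P$ is active. An agent of degree one is passive. An item of degree one has a single positive share, so it is not in $H$ and this share may move freely in $[0,1]$.

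For each edge $(i,j)$ of $P$, let $\mu_{ij}>0$ be an estimate of $\partial_jG_i(z_i)$. For $j\in B_i$ we use the exact value $\mu_{ij}=\theta$. Consider the following equations for a vector $\Delta$ supported on $P$:
\begin{align*}
\Delta_{ij}+\Delta_{i'j}&=0&&\text{for each item $j$ with two edges $(i,j),(i',j)$ on $P$,}\\
\mu_{ij}\Delta_{ij}+\mu_{ij'}\Delta_{ij'}&=0&&\text{for each agent $i$ with two edges $(i,j),(i,j')$ on $P$.}
\end{align*}
\begin{itemize}[itemsep=0pt]
\item If $P$ is a path, there is a nonzero solution. The potential is affine in the shares of the passive agents, and we choose the sign of $\Delta$ so that it does not decrease.
\item If $P$ is a cycle with all its items in $H$, then all $\mu_{ij}$ equal $\theta$. We let $\Delta$ alternate between $1$ and $-1$.
\item If $P$ is a cycle through an item $j_0\notin H$, we omit the equation of $j_0$ and take a nonzero solution of the others. We choose its sign so that the total share of $j_0$ does not increase.
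\end{itemize}

\emph{Making a step.} Move $z$ in direction $\Delta$ until a share becomes integral or an uncovered active agent reaches $z_i(B_i)=1$. Trim each agent of the latter kind by setting her shares outside $B_i$ to zero. One of her two moving shares lies outside $B_i$, since otherwise $z_i(B_i)$ would be constant. Hence every step reduces the number of fractional shares, and there are at most $nm$ steps.

A covered agent stays covered, as her two shares move by opposite amounts. For an uncovered active agent on $P$, let $\sigma$ and $\sigma'$ be the changes in her shares of $j$ and $j'$. They have opposite signs and absolute value at most one. By \eqref{eq:multi}, the move changes $G_i(z_i)$ by
\[
\sigma\,\partial_jG_i+\sigma'\,\partial_{j'}G_i+\sigma\sigma'\,\partial_j\partial_{j'}G_i\ \ge\ \sigma\mu_{ij}+\sigma'\mu_{ij'}-2\delta=-2\delta .
\]
This maintains \eqref{eq:inv}.

\emph{The final allocation.} At the end, $z$ describes disjoint bundles $S_i$ with $\sum_iw_i\log h_i(S_i)\ge-0.129$. Each $S_i$ contains at most one item of $B_i$. Indeed, when $i$ became passive, she either held exactly one item and nothing else, or she held no item of $B_i$ in full and had at most one fractional share. Each $j\in H$ lies in some $S_i$ with $j\in B_i$, and Lemma~\ref{lem:auction}(i) gives
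\[
w_i\log f_i(S_i)\ge w_i\log\kappa+b_{ij}\ge w_i\log h_i(S_i)+\beta_j-\delta .
\]
For the agents without an item of $H$, we use $f_i\ge h_i$. Since $\beta_j\le\delta$ for $j\notin H$, summing over the agents proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Lemmas~\ref{lem:good} and~\ref{lem:round}, and add $2\delta$ for the change of weights. For the original instance, we obtain
\[
\log\frac{\OPT}{\NSW(\mathcal S)}\le D(w)+\log c+0.129+15nm\delta<D(w)+0.5877<D(w)+\log1.8 .
\]
The bound on the running time follows from Lemmas~\ref{lem:auction} and~\ref{lem:round} and the choice of $K$.
\end{proof}

\subsection{Our techniques and comparison with previous approaches}\label{sec:tech}
The algorithms in \cite{LV,GHLVV,CKMV} set aside $n$ items for a matching, and those in \cite{FHLZ,BFHLZ} mark one unit of large items for every agent. Here, an item is set aside only if it is large compared with an agent's level, and the levels are determined by an auction. The auction is a variant of the classical one for the assignment problem \cite{Ber}. The value $\Phi$ is modeled on the spending-restricted equilibria of Cole and Gkatzelis \cite{CG}. Its useful feature is that the excess value $\beta_j$ belongs to the item. It is collected whichever owner receives $j$, so the rounding is free to move large items around.

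The integral in Lemma~\ref{lem:upper} is the continuous form of the non-oblivious potential of Filmus and Ward \cite{FW}; see also \cite{ZDCHY}. Treating an additive part separately, without the loss of $c$, is an idea of Sviridenko, Vondr\'ak, and Ward \cite{SVW}. We do not maximize a potential function. Lemma~\ref{lem:good} needs only small regret, which holds however irregularly the auction depends on $\xi$. The reweighted averaging in \eqref{eq:opt} is Natura's argument from \cite{GHLVV}.

Cancelling cycles without decreasing any agent's multilinear value is due to Chekuri, Kulkarni, Mehta, and Vondr\'ak \cite{CKMV}. Their rounding may then cost each agent a whole item. We apply the technique to the proxy, continue along paths, and account for the last item in expectation. The proxy is designed for this last step. An item worth about as much as the level is risky if counted in full, while counting it additively overrates it when it duplicates the rest of the bundle. The function $\alpha$ balances these two effects, which are the two extreme points in Case 2 of Lemma~\ref{lem:last}.

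\section{A lower bound for asymmetric NSW}\label{sec:hard}
We now prove Theorem~\ref{thm:hard}. The instance has one agent with most of the weight, on whom any efficient algorithm already loses the factor $c$. She competes with a group of agents of small total weight, in separate blocks of items. An optimal allocation gives her half of the blocks, but an algorithm cannot learn which half. It can split every block evenly, which costs the group more than a factor $c$. Or it can split the blocks unevenly, which costs the heavy agent more than a factor $c$.

The use of scarce large items and of unit-demand agents as constraints follows the integrality gap in \cite{BFHLZ}. The way we hide sets from value queries follows \cite{MSV,Von}. The trade-off just described is captured by the function
\[
J(x,y)=\log\Big(1-\Big(\frac{\ee^{-x}+\ee^{-y}}2\Big)^2\Big)-\frac{x+y-1}{\ee-1},
\]
where $\log0=-\infty$.

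\begin{lemma}\label{lem:gap}
There is a $\gamma>0$ such that for all $x,y\in[0,1]$,
\[
J(x,y)+\gamma\log(1-\ee^{x-1})\le-(1+2\gamma)\log c-0.007\gamma .
\]
\end{lemma}
\begin{proof}
Let $t=x+y$. The AM-GM inequality and the strict concavity of $\log(1-\ee^{-t})$ give
\[
J(x,y)\le\log(1-\ee^{-t})-\frac{t-1}{\ee-1}\le-\log c,
\]
with equality throughout only at $x=y=\frac12$. As $\ee^J$ is continuous, there is a $\gamma>0$ such that $J(x,y)\le-\log c-\gamma$ whenever $x\le0.495$. Since $2\log c+0.007<0.925$, the claim follows for such $x$. For $x\ge0.495$, it follows from $J\le-\log c$ and $\log(1-\ee^{-0.505})<-0.925$.
\end{proof}

\subsection{Constructing the instance}
Fix $\gamma$ as in Lemma~\ref{lem:gap}, a sufficiently small constant $\eps>0$, and $k=\lceil2\log(1/\eps)/\eps\rceil$. Let $q$ be a large even integer. There are $q$ \emph{blocks}, and block $b$ consists of two \emph{pools} $P_b$ and $Q_b$ of $kq$ items each. There are also $q/2$ further items, called \emph{prizes}. Thus $m=\Theta(q^2)$. Independently and uniformly at random, choose a subset $P^*$ of size $q$ in every pool $P$, and a set $Z$ of $q/2$ blocks.

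Let $\zeta(t)=\ee^{-t}$ for $0\le t\le\eps$, and $\zeta(t)=\ee^{-\eps}(1+\eps-t)$ for $\eps\le t\le1$. This function is positive, decreasing, and convex, and $\zeta(t)\le\ee^{-t}$. For each pool $P$, define
\[
u_P(S)=\frac{\big(\ee^{-|S\cap(P\setminus P^*)|/q}\,\zeta(|S\cap P^*|/q)-\eps\big)^+}{1-\eps}.
\]
Then $u_P(\emptyset)=1$ and $u_P(P^*)=0$. For $\sigma,\tau\ge0$, let
\[
\Gamma(\sigma,\tau)=\tfrac14\Big((\sigma+\tau)^2-\big((|\sigma-\tau|-\eps)^+\big)^2\Big).
\]
The agents are listed below. Their weights sum to some $W\in[1+2\gamma,1+2\gamma+\eps]$, and are to be divided by $W$.
\begin{itemize}[itemsep=2pt]
\item The \emph{heavy agent} has weight $1$ and valuation
\[
v_0(S)=1-\Gamma\Big(\frac2q\sum_{b\in Z}u_{P_b}(S),\ \frac2q\sum_{b\notin Z}u_{P_b}(S)\Big).
\]
\item Each block $b$ has a \emph{block agent} of weight $2\gamma/q$. Her value $v_b(S)$ is $1$ if $S$ contains a prize, and $1-u_{Q_b}(S)$ otherwise.
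\item Each block $b$ has $(2k-1)q$ \emph{light agents} of weight $\eps/(2kq^2)$. Such an agent values a set at its best item. Items of $P_b$ are worth $\exp\big(\frac{4k}{(\ee-1)\eps}\big)$, items of $Q_b$ are worth $1$, and all others are worth $0$.
\end{itemize}

\begin{lemma}
All these functions are monotone submodular valuations.
\end{lemma}
\begin{proof}
This is clear for the light agents, and all the functions vanish on the empty set. Call a set function \emph{good} if it is nonnegative, nonincreasing, and supermodular. Let $u=(u_1,u_2)$ be a pair of good functions. Let $\Psi:\mathbb{R}_{\ge0}^2\to\mathbb{R}_{\ge0}$ be such that, for every $\Delta\ge0$, the increment $\Psi(x+\Delta)-\Psi(x)$ is nonnegative and nondecreasing in $x$. Then $\Psi(u)$ is good. Indeed, for $S\subseteq T$, $j\notin T$, and $\Delta=u(T)-u(T+j)$,
\[
\Psi(u(S))-\Psi(u(S+j))\ge\Psi(u(S+j)+\Delta)-\Psi(u(S+j))\ge\Psi(u(T))-\Psi(u(T+j))\ge0 .
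\]
The condition on $\Psi$ holds for $x_1x_2$ and for $(x_1-\eps)^+$. It also holds for $\Gamma$, whose partial derivatives are continuous, nonnegative, and nondecreasing in both variables.

A nonnegative, decreasing, convex function of $|S\cap P^*|$ or of $|S\cap(P\setminus P^*)|$ is good. So are the indicator of containing no prize, and averages of good functions. It follows that $u_P$, $1-v_0$, and $1-v_b$ are good.
\end{proof}

\subsection{Analysis}
We first show that the hidden sets cannot be detected. Define \emph{reference} functions that do not depend on them:
\[
\bar u_P(S)=\frac{(\ee^{-|S\cap P|/q}-\eps)^+}{1-\eps},\qquad\bar v_0(S)=1-\Big(\frac1q\sum_b\bar u_{P_b}(S)\Big)^2 .
\]
Define $\bar v_b$ like $v_b$, with $\bar u_{Q_b}$ in place of $u_{Q_b}$. The light agents keep their valuations.

\begin{lemma}\label{lem:hide}
For every fixed $S\subseteq M$, with probability $1-2^{-\Omega(q)}$ all agents value $S$ as in the reference instance.
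\end{lemma}
\begin{proof}
If $|S\cap P|\ge q\log(1/\eps)$, then $u_P(S)=\bar u_P(S)=0$. Otherwise, the expected size of $S\cap P^*$ is at most $\eps q/2$. By Hoeffding's inequality for sampling without replacement, $|S\cap P^*|\le\eps q$ with probability $1-2^{-\Omega(q)}$, and then $u_P(S)=\bar u_P(S)$. By the same inequality, the averages of $\bar u_{P_b}(S)$ over $b\in Z$ and over $b\notin Z$ differ by at most $\eps$ with probability $1-2^{-\Omega(q)}$. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Put $\pi=2/(\ee-1)$. A light agent of block $b$ contributes $\pi/q^2$ to $W\log\NSW$ if she has an item of $P_b$, and at most $0$ otherwise.

Consider the following allocation. For $b\in Z$, the heavy agent gets $P_b^*$ and the block agent gets a prize. For $b\notin Z$, the block agent gets $Q_b^*$. Each light agent gets one of the remaining items of her block. All block agents have value $1$, and the heavy agent has value $1-\Gamma(0,1)\ge1-\eps$. Therefore
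\begin{equation}\label{eq:yes}
W\log\OPT\ge\pi(k-\tfrac12)-O(\eps).
\end{equation}

Next, let $\mathcal S$ be any allocation whose value $\overline{\NSW}(\mathcal S)$ in the reference instance is positive. Suppose the heavy agent gets $x_bq$ items of $P_b$. Every light agent needs an item of her block. Hence $x_b\le1$, and block agent $b$ gets at most $(1-x_b)q$ items of $Q_b$. Let $Y$ be a set of $q/2$ blocks whose block agents have no prize. Let $x$ and $y$ be the averages of $x_b$ over $Y$ and over the other blocks.

We use the bounds $\bar u_P(S)\le\ee^{-|S\cap P|/q}$ and $1-\bar u_P(S)\le(1-\ee^{-|S\cap P|/q})/(1-\eps)$. With Jensen's inequality, they show that the three kinds of agents contribute at most
\[
\log\Big(1-\Big(\frac{\ee^{-x}+\ee^{-y}}2\Big)^2\Big)+O(\eps),\qquad\gamma\log(1-\ee^{x-1})+O(\eps),\qquad\pi\Big(k-\frac{x+y}2\Big)
\]
to $W\log\overline{\NSW}(\mathcal S)$, respectively. Here the block agents outside $Y$ contribute at most $0$. By \eqref{eq:yes} and Lemma~\ref{lem:gap},
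\[
W\log\frac{\overline{\NSW}(\mathcal S)}{\OPT}\le J(x,y)+\gamma\log(1-\ee^{x-1})+O(\eps)\le-(1+2\gamma)\log c-0.007\gamma+O(\eps).
\]
For small enough $\eps$, there is thus a constant $\eps_0>0$, independent of $q$, such that $\overline{\NSW}(\mathcal S)<\OPT/(c+\eps_0)$ for every allocation $\mathcal S$.

Finally, consider an algorithm making at most $N$ queries, and fix its random bits. Run it on the reference instance, and list the queried sets and the $n$ bundles of its output. This list does not depend on the hidden sets. By Lemma~\ref{lem:hide}, with probability at least $1-(N+n)2^{-\Omega(q)}$, all listed sets have their reference values in the true instance. In that case, the algorithm has the same run on the true instance, and its output is not a $(c+\eps_0)$-approximation. Success probability $1/2$ therefore requires $N=2^{\Omega(q)}=2^{\Omega(\sqrt m)}$.
\end{proof}

\section{Conclusion}\label{sec:conc}
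We have given a $1.8$-approximation for symmetric NSW with submodular valuations, and shown that the factor $\ee/(\ee-1)$ is unattainable with value queries for arbitrary weights. The main remaining question is whether $\ee/(\ee-1)$ is attainable in the symmetric case. Up to negligible errors, our entire loss beyond this factor is the constant $0.129$ in Lemma~\ref{lem:last}. Our lower bound does not carry over to that case, as it relies on many agents of negligible weight.

It would also be interesting to remove the factor $\ee^{D(w)}$ from Theorem~\ref{thm:main}, to find a deterministic version of the algorithm, and to strengthen Theorem~\ref{thm:hard}, where the constant $\eps_0$ is very small.

\appendix
\section{Two numerical inequalities}\label{sec:app}
\begin{lemma}\label{lem:num}
For $\theta=0.89$ and $0<p<1$, the functions in \eqref{eq:phi} and \eqref{eq:psi} satisfy $\phi(p)\ge-0.129$ and $\psi(p)\ge-0.129$.
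\end{lemma}
\begin{proof}
Put $r=1-p\theta$ and $s=r+\theta$. Differentiating,
\[
\phi'(p)=\log\frac sr-\theta\Big(\frac{1-p}r+\frac ps\Big),\qquad\phi''(p)=\frac{\theta^2\big(1-\theta^2(1-p+p^2)\big)}{r^2s^2}>0 .
\]
At $p=0.69$ we have $r=0.3859$ and $s=1.2759$, which give $\phi(0.69)>-0.1271$ and $|\phi'(0.69)|<0.0005$. By convexity, $\phi>-0.1276$ on $(0,1)$.

Next, let $\lambda=\log(\ee\theta)\in(0.8834,0.8835)$, and write $\psi=\psi_1+\psi_2$, where
\[
\psi_1(p)=(1-p)\log\frac{1-p\theta}{1-p},\qquad\psi_2(p)=\lambda p-\log(1+(\ee-1)p).
\]
The function $\psi_2$ is convex. The function $\psi_1$ is concave, being the perspective of the logarithm composed with an affine map. Its values include $\psi_1(0)=0$, $\psi_1(\frac12)=\frac12\log1.11>0.052$, and $\psi_1(\frac34)=\frac14\log1.33>0.07$. For $t>0$, the inequality $\log X\le tX-1-\log t$ gives
\begin{equation}\label{eq:tangent}
t(\ee-1)p-\log(1+(\ee-1)p)\ge1-t+\log t .
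\end{equation}
We distinguish three ranges of $p$.
\begin{itemize}[itemsep=2pt]
\item If $p\le\frac12$, then $\psi_1(p)\ge0.104\,p$. Since $\lambda+0.104>0.5746(\ee-1)$, inequality \eqref{eq:tangent} with $t=0.5746$ gives $\psi(p)>-0.1287$.
\item If $\frac12\le p\le\frac34$, then $\psi_1(p)\ge0.052$. Since $\lambda>0.514(\ee-1)$, inequality \eqref{eq:tangent} with $t=0.514$ gives $\psi_2(p)>-0.18$. Hence $\psi(p)>-0.128$.
\item If $p\ge\frac34$, then $\psi_1(p)\ge(1-p)\log1.33\ge0.28(1-p)$. We have $\psi_2(1)=\log\theta$ and $\psi_2'(1)=\lambda-1/c<0.26$, so convexity gives $\psi_2(p)\ge\log\theta-0.26(1-p)$. Hence $\psi(p)\ge\log\theta>-0.117$.\qedhere
\end{itemize}
\end{proof}

\end{document}
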